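\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem*{quest}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\Z}{\mathbb{Z}}

\title{Every exotic pair is related by a contact cork}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any two homeomorphic, closed, simply connected smooth 4-manifolds differ by removing a contractible Stein domain and regluing it by a contactomorphism of its boundary. One such domain accounts for any finite list of smooth structures. We also show that Gompf's manifolds $C(\kappa,m)$ are Stein for every knot $\kappa$ and every $m<0$, with their torus twists acting by contactomorphisms.
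\end{abstract}

\maketitle

\section{Introduction}

A cork $(C,f)$ consists of a compact contractible smooth 4-manifold $C$ and a diffeomorphism $f$ of $\partial C$ with no smooth extension over $C$. To \emph{twist} a 4-manifold $X\supset C$ by $f$ is to remove $C$ and reglue it by $f$. The cork theorem \cite{CFHS96,Mat96} says that every exotic pair of closed simply connected 4-manifolds is related by such a twist. Akbulut and Matveyev \cite{AM98} showed that $C$ can be taken to be Stein, and Melvin and Schwartz \cite{MS21} extended the smooth theorem to finite lists of manifolds.

None of these results makes the twist compatible with the Stein structure. Indeed, the involution of Akbulut's cork does not preserve the contact structure on the boundary, and this is one way to see that it does not extend \cite{AM97,AK12}. Recently, Teng \cite{Ten26} found Stein structures on Gompf's infinite order cork $C(1,1;-1)$ \cite{Gom17} and on a family of modifications $C_m$, and asked whether their twists are contactomorphisms. We adopt the term suggested there.

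\begin{defn}
A \emph{contact cork} is a cork $(C,f)$ in which $C$ is a Stein domain and $f$ preserves the induced contact structure on $\partial C$.
\end{defn}

Twisting a contact cork exchanges two Stein fillings of one contact manifold. Particular exchanges of this kind come from Hayden's description of some corks as branched covers of holomorphic disks \cite{Hay21}. Our main result is that they account for all exotic smooth structures on closed simply connected 4-manifolds.

\begin{mainthm}[Contact cork theorem]\label{thmA}
Let $G$ be a finite subgroup of $U(2)$. Let $X_g$, $g\in G$, be closed, simply connected, oriented smooth 4-manifolds, each orientation-preservingly homeomorphic to $X=X_e$. Then there are a contractible Stein domain $C$, smoothly embedded in $X$, and an action of $G$ on $\partial C$ by contactomorphisms, such that twisting $X$ by $g$ gives $X_g$ for every $g$. In particular, every exotic pair is related by a contact cork whose twist is an involution.

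If $b_2^-(X)$ is even, we can also arrange that $X-\inter C$, with its orientation reversed, is a Stein filling of the same contact manifold. This is impossible if $b_2^-(X)$ is odd.
\end{mainthm}

Baykur \cite{Bay06} split every closed oriented 4-manifold into two Stein fillings of one contact manifold. The second paragraph of Theorem \ref{thmA} determines, in the simply connected case, when the positively oriented piece can be contractible. Another consequence is that every exotic pair is related by a positive monodromy substitution (Corollary \ref{monodromy}).

To prove Theorem \ref{thmA}, we will show that finitely many contractible 2-handlebodies with a common boundary can be shrunk, by removing the same homology cobordism from each, to Stein fillings of a single contact manifold (Theorem \ref{simultaneous}). With a ball removed, each handlebody is a Weinstein cobordism from an overtwisted sphere, and by Eliashberg's classification the positive ends all agree. The overtwisted sphere has no filling, but one Weinstein 1-handle and one Weinstein 2-handle turn it into the boundary of a contractible Stein domain. We carry this pair of handles up through each cobordism and attach all of the pairs to the common positive end. On the $i$-th cobordism, the $i$-th pair makes the negative end fillable, and the others are just further Weinstein handles.

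The pair of handles is a contact-geometric form of the modifications in \cite{AM98,AY13}. Superimposing attaching spheres in general position to reach a common positive end is an idea of Lazarev \cite{Laz20} in higher dimensions; see \cite{EH02,CEt20} for related cobordisms in dimension four. The new point is that our cobordism is a homology cobordism whose effect on every filling can be undone smoothly.

Theorem \ref{thmA} has no analogue for arbitrary infinite lists, even smoothly \cite[Introduction]{MS21}. Our second result covers the infinite families that Gompf's construction produces. Let $P$ be the exterior of a knot $\kappa\subset S^3$, and let $I=[-1,1]$. Gompf's contractible manifold $C(\kappa,m)$ is $P\times I$ with an $m$-framed 2-handle attached along a meridian in $P\times\{1\}$. Each class $v$ in the first homology of the torus $\partial P\times\{0\}$ defines a \emph{torus twist} $f_v$ of the boundary, which translates the parallel tori in a collar once around $v$.

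\begin{mainthm}\label{thmB}
\leavevmode
\begin{enumerate}
\item For every knot $\kappa$ and every $m<0$, the manifold $C(\kappa,m)$ has a Stein structure for which the torus twists are realized by an action of $\Z^2$ by contactomorphisms.
\item Let $C$ be any compact contractible 4-manifold, and let $T\subset\partial C$ be a torus that bounds the exterior of a knot in $S^3$. Then $C$ contains a contractible Stein domain $C'$, with an action of $H_1(T)$ on $\partial C'$ by contactomorphisms, such that twisting $C'$ by $v$ has the same effect as twisting $C$ by $f_v$ in every 4-manifold containing $C$.
\end{enumerate}
\end{mainthm}

Thus all of Gompf's corks $C(r,s;m)$ with $r,s>0>m$ are infinite order contact corks. For $C(1,1;-1)$ this answers Teng's question for a suitable Stein structure, which we have not compared with the one drawn in \cite{Ten26}. Part (2) applies to the corks $C_m$, since they differ from $C(1,1;-1)$ on only one side of the torus.

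Theorem \ref{thmB} rests on the fact that $M\times I$ is Stein for every taut sutured manifold $M$ with sutures on each boundary component (Proposition \ref{taut}). We prove this by attaching Avdek's handles \cite{Avd21} along a sutured hierarchy. It is a four-dimensional counterpart of the constructions of contact structures in \cite{HKM00,CH05}; compare Massoni's Liouville thickenings of taut foliations \cite{Mas24}.

The embedding in Theorem \ref{thmA} is only smooth, which leaves the following open.

\begin{quest}
Suppose that two closed simply connected symplectic 4-manifolds are related by a homeomorphism preserving $c_1$ and the symplectic class. Are they related by a symplectically embedded contact cork?
\end{quest}

\subsection{Organization of the paper.}
Section \ref{nutshell} collects the tools, including the pair of handles described above. Section \ref{section-simultaneous} constructs the common contact boundary, and Section \ref{section-main} deduces Theorem \ref{thmA}. Theorem \ref{thmB} is proved in Section \ref{section-infinite}.

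\section{The tools in a nutshell}\label{nutshell}

\subsection{Conventions}

Manifolds are smooth and oriented, and contact structures are positive and cooriented. A \emph{2-handlebody} is built from one 4-ball with 1- and 2-handles. A \emph{filling} of a closed 3-manifold $Y$ is a compact 4-manifold whose boundary is identified with $Y$. Two fillings $W,W'$ give a closed manifold $W\cup -W'$. We write $h(K)$ for the 2-handle attached along a framed knot $K$, and $K^*$ for its belt circle, framed by the cocore. So $h(K^*)$ undoes the surgery on the boundary.

We use three standard facts.
\begin{enumerate}
\item[(i)] Weinstein 1-handles, and Weinstein 2-handles along Legendrian knots, can be attached to any contact 3-manifold. The 2-handles have framing one less than the contact framing. Handles with disjoint attaching spheres can be attached in any order. A Weinstein filling of a contact manifold can be deformed to a Stein filling of it \cite{Eli90,Gom98,CE12}.
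\item[(ii)] Each homotopy class of plane fields on a closed 3-manifold contains exactly one overtwisted contact structure up to isotopy \cite{Eli89}.
\item[(iii)] Plane fields on an integral homology sphere are classified up to homotopy by $\theta=c_1^2-2\chi-3\sigma$, computed on any almost complex filling \cite{Gom98}. A contractible filling gives $\theta=-2$.
\end{enumerate}

\subsection{Two smooth lemmas}

Both lemmas are familiar from proofs of the cork theorem \cite{CFHS96,Mat96,MS21}.

\begin{lemma}\label{cancel}
\leavevmode
\begin{enumerate}
\item[(a)] For a framed link $K\subset\partial N$, the manifold $N\cup h(K)\cup h(K^*)$ is diffeomorphic rel boundary to the result of surgery on $N$ along a copy of $K$ pushed into the interior.
\item[(b)] Let $M$ be a simply connected 4-manifold, and let $c_1,\dots,c_k$ be disjoint framed circles in the interior of $M\#k(S^1\times S^3)$. Suppose that $c_l$ meets the nonseparating 3-sphere of the $l$-th summand algebraically once and misses those of the other summands. Then surgery on these circles gives $M$, rel boundary.
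\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the handles form the double of the trace of the surgery, which is $\partial N\times I$ surgered along $K\times\{0\}$. In (b), each $c_l$ is freely homotopic to the core circle of the $l$-th summand, up to orientation. Homotopic links in a 4-manifold are isotopic, and surgery on the core of $S^1\times S^3$ gives $S^4$ with either framing.
\end{proof}

\begin{lemma}\label{slide}
Suppose that a simply connected 4-manifold is built from a connected submanifold $B$ by attaching handles of positive index over a connected region $M\subset\partial B$, and that $\pi_1(M)\to\pi_1(B)$ is onto. Let $B_1$ be the union of $B$ and the 1-handles. Given finitely many elements of $\pi_1(B_1)$, we can change the handles of index two and three so that these elements are represented by the attaching circles of distinct 2-handles.
\end{lemma}

\begin{proof}
The attaching circles of the 2-handles normally generate $\pi_1(B_1)$. For each given element, create a canceling 2/3-handle pair and slide the new 2-handle over the old ones. Every loop in $B_1$ is homotopic into the region where the 2-handles are attached, so the bands can realize any product of conjugates.
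\end{proof}

\subsection{From an overtwisted sphere to a Stein domain}

The next lemma is the basis of the construction.

\begin{lemma}\label{key}
There is an overtwisted contact structure $\xi_0$ on $S^3$, homotopic as a plane field to the standard one, with the following property. Let $(S^1\times S^2,\zeta)$ be obtained from $(S^3,\xi_0)$ by attaching a Weinstein 1-handle. Then there are a Legendrian knot $r\subset(S^1\times S^2,\zeta)$ and a contractible Stein domain $A$ such that
\begin{enumerate}
\item $r$ generates $H_1(S^1\times S^2)$, and Legendrian surgery on $r$ gives the contact boundary of $A$;
\item $A\cup h(r^*)\cong S^2\times D^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Gompf's standard form for fronts in $\partial(S^1\times B^3)$ \cite{Gom98}. Draw the following front from left to right. Start with three horizontal strands leaving the 1-handle. Insert a left cusp between the upper two, let each branch of the cusp cross the old strand next to it, and join these two old strands by a right cusp. Then let the lower two of the three remaining strands cross, and return to the 1-handle.

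This is a knot $K_0$, the usual Legendrian form of Mazur's curve. Orient it to pass over the handle twice to the right and once to the left. Its three crossings are positive, one cusp is traversed upward, and the other downward. Hence $\tb(K_0)=2$ and $\rot(K_0)=0$. When the 1-handle is drawn as a dotted circle, $K_0$ is unknotted in $S^3$, because the last crossing becomes a kink and only two crossings remain. Let $K$ be the stabilization of $K_0$ with $(\tb,\rot)=(1,1)$, and attach a Weinstein 2-handle along $K$. Its framing is $0$, and the result is a contractible Stein domain $A$.

Let $\ell_0$ be a horizontal strand that runs over the 1-handle above $K$, directed to the right. It has $(\tb,\rot)=(0,0)$, and it is a meridian of the dotted circle, unlinked from $K$. Let $\ell$ be its stabilization with $(\tb,\rot)=(-1,1)$. Perform contact $(+1)$-surgery on $\ell\subset\partial A$, and call the resulting contact structure $\zeta$. The smooth framing is $0$, so $h(\ell)$ cancels the 1-handle and leaves a 0-framed unknot. Thus $A\cup h(\ell)\cong S^2\times D^2$, and $\zeta$ lives on $S^1\times S^2$. By the cancellation lemma \cite{DG04}, this surgery is undone by Legendrian surgery on a knot $r$ with $r^*=\ell$. Since $\partial A$ is a homology sphere, $r$ generates $H_1(S^1\times S^2)$.

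It remains to identify $\zeta$. Take $\ell$ inside a standard neighborhood of $\ell_0$. A Legendrian divide on the boundary of this neighborhood has the surgery slope, so after the surgery it bounds a disk whose framing is the contact framing. Hence $\zeta$ is overtwisted. Next, $c_1(\zeta)$ is the obstruction to extending Gompf's trivialization over the two surgery solid tori. It is Poincar\'e dual to
\[
\rot(K)\mu_K+\rot(\ell)\mu_\ell=\mu_K+\mu_\ell,
\]
where $\mu_K$ and $\mu_\ell$ are meridians \cite{Gom98,DGS04}. The dotted circle imposes the relation $\mu_K+\mu_\ell=0$, so $c_1(\zeta)=0$.

As $H^2(S^1\times S^2)$ has no torsion, $\zeta$ is homotopic to the connected sum of the standard contact structure with a plane field on $S^3$. Let $\xi_0$ be the overtwisted structure in the latter class. By (ii), $\zeta$ is isotopic to the result of attaching a Weinstein 1-handle to $(S^3,\xi_0)$. This handle and $h(r)$ form an almost complex homology cobordism from $(S^3,\xi_0)$ to $\partial A$. So $\theta(\xi_0)=-2$, and $\xi_0$ is homotopic to the standard structure.
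\end{proof}

We also need Eliashberg's existence theorem for Weinstein cobordisms with an overtwisted negative end \cite[Theorem 13.1]{CE12}. We recall the proof, since we need to know the positive end.

\begin{lemma}\label{flexible}
Let $W=B^4\cup H$ be a 2-handlebody with boundary $Y$ and an almost complex structure $J$, where $H$ is the union of the 1- and 2-handles. Let $\xi$ be an overtwisted contact structure on $Y$ that is homotopic to the field of $J$-complex tangencies. Then $H$ is a Weinstein cobordism from $(S^3,\xi_0)$ to $(Y,\xi)$.
\end{lemma}

\begin{proof}
Choose many disjoint overtwisted disks in $(S^3,\xi_0)$. Attach the 1-handles away from them, and make the attaching link of the 2-handles Legendrian and disjoint from them. A stabilization changes $(\tb,\rot)$ of a component by $(-1,\pm1)$. A Legendrian connected sum with the boundary of an unused overtwisted disk changes it by $(+1,\pm1)$. Neither move changes the smooth link. So we can realize the given framings and the rotation numbers prescribed by $J$, leaving one disk untouched.

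Since $\xi_0$ is homotopic to the standard structure, the resulting almost complex structure on $H$ extends over $B^4$. The extension is homotopic to $J$ by the choice of rotation numbers. The positive end is therefore overtwisted and homotopic to $\xi$, and we apply (ii).
\end{proof}

\section{Finitely many fillings become Stein at once}\label{section-simultaneous}

In this section, we prove the following auxiliary theorem.

\begin{thrm}\label{simultaneous}
Let $W_1,\dots,W_n$ be 2-handlebodies filling the same 3-manifold $Y$. Suppose that they carry almost complex structures whose fields of complex tangencies on $Y$ are homotopic. Then there are a closed connected contact manifold $(Y',\xi')$, Stein fillings $W_1',\dots,W_n'$ of it, and an integral homology cobordism $U$ from $Y'$ to $Y$, such that the following hold whenever $W_i$ is simply connected.
\begin{enumerate}
\item $W_i'\cup U$ is diffeomorphic to $W_i$ rel $Y$.
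\item The resulting inclusion $W_i'\to W_i$ is a homotopy equivalence.
\item $W_i'\cup-W_j'\cong W_i\cup-W_j$ for every $j\ne i$.
\end{enumerate}
\end{thrm}

\begin{proof}
\emph{Step 1: the contact manifold.}
Fix an overtwisted structure $\xi$ on $Y$ in the given homotopy class. By Lemma \ref{flexible}, $W_i=B^4\cup H_i$, where $H_i$ is a Weinstein cobordism from $(S^3,\xi_0)$ to $(Y,\xi)$. A small Darboux ball in $S^3$ that misses the attaching spheres of $H_i$ is carried to $Y$ by the Liouville flow. Darboux balls are unique up to contact isotopy, so we may assume that we get the same ball in $Y$ for every $i$.

Attach Weinstein 1-handles $t_1,\dots,t_n$ inside this ball. Each $H_i$ becomes a Weinstein cobordism $\widehat H_i$ from $(S^3,\xi_0)$ to one and the same contact manifold
\[
\widehat Y=Y\#n(S^1\times S^2).
\]
Let $S_l\subset\widehat Y$ be the belt sphere of $t_l$.

In $\widehat H_i$, attach $t_i$ first. The level just above it is $(S^1\times S^2,\zeta)$, which contains the knot $r$ of Lemma \ref{key}. The attaching spheres of the remaining handles have dimension at most one. After a small Legendrian isotopy, $r$ misses them and flows up to a Legendrian knot $r_i\subset\widehat Y$. By construction,
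\begin{equation}\label{dual}
r_i\text{ meets }S_i\text{ algebraically once and is disjoint from }S_l\text{ for }l\ne i.
\end{equation}
Further small Legendrian isotopies make $r_1,\dots,r_n$ pairwise disjoint and preserve \eqref{dual}. Define $(Y',\xi')$ by Legendrian surgery on this link.

\smallskip
\emph{Step 2: the Stein fillings.}
Legendrian surgery on $r$ turns $(S^1\times S^2,\zeta)$ into $\partial A$. The handles of $\widehat H_i$ other than $t_i$ are attached away from $r$, so we can attach them to $A$ instead. This gives a Weinstein domain $M_i$ whose boundary is the Legendrian surgery of $\widehat Y$ along $r_i$ alone. The knots $r_l$ with $l\neq i$ are Legendrian in $\partial M_i$, and
\[
W_i'=M_i\cup\bigcup_{l\ne i}h(r_l)
\]
is a Stein filling of $(Y',\xi')$.

\smallskip
\emph{Step 3: the cobordism.}
Build $U$ from $Y'$ by attaching $h(r_1^*),\dots,h(r_n^*)$, which returns us to $\widehat Y$, and then 3-handles along $S_1,\dots,S_n$, which returns us to $Y$. Upside down, $U$ consists of the handles $t_l$ and $h(r_l)$. It is a homology cobordism by \eqref{dual}.

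\smallskip
\emph{Step 4: the smooth identifications.}
Put $N_i=M_i\cup h(r_i^*)$, a filling of $\widehat Y$. The handle $h(r_i^*)$ can be attached directly to $A$, where it produces $S^2\times D^2$. The handles of $H_i$ are attached away from the ball containing the feet of all the $t_l$. It follows that $N_i$ is the boundary sum of $W_i$ with fillings of the $n$ summands $S^1\times S^2$ of $\widehat Y$. The $i$-th of these is $S^2\times D^2$, and the others are $S^1\times B^3$. We recall that $S^2\times D^2$ and $S^1\times B^3$ glue to give $S^4$ by every identification of their boundaries.

Now assume that $W_i$ is simply connected. Attaching the 3-handles to $N_i$ gives
\[
Z_i\cong W_i\#(n-1)(S^1\times S^3)
\]
rel $Y$, with one summand for each $l\neq i$. The 2-handles belonging to different $r_l$ commute. So Lemma \ref{cancel}(a) shows that $W_i'\cup U$ is obtained from $Z_i$ by surgery on the circles $r_l$, $l\ne i$. The nonseparating 3-sphere of the $l$-th summand meets $\widehat Y$ in $S_l$. By \eqref{dual} and Lemma \ref{cancel}(b), the surgery gives $W_i$. This proves (1).

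We obtain $Z_i$ from $M_i$ by attaching 3-handles and a 2-handle along $r^*$, which is nullhomotopic in $A$. Thus $\pi_1(M_i)\cong\pi_1(Z_i)$ is free, and the $r_l$ with $l\neq i$ are conjugate to a free basis. So $W_i'$ is simply connected. Since $U$ is a homology cobordism, (2) follows.

Finally, $W_i'\cup-W_j'$ consists of $M_i$, the handles $h(r_l)$ for $l\ne i$, the handles $h(r_l^*)$ for $l\ne j$, and $-M_j$. Here $M_i\cup h(r_i^*)=N_i$ and $h(r_j)\cup-M_j=-N_j$, and the other handles come in pairs. By Lemma \ref{cancel}(a), $W_i'\cup -W_j'$ is obtained from
\[
N_i\cup-N_j\cong(W_i\cup-W_j)\#(n-2)(S^1\times S^3)
\]
by surgery on the circles $r_l$, $l\ne i,j$. The manifold $W_i\cup-W_j$ is simply connected, because $\pi_1(Y)$ maps onto the fundamental group of the 2-handlebody $W_j$. So (3) follows from Lemma \ref{cancel}(b).
\end{proof}

\section{Every exotic pair is related by a contact cork}\label{section-main}

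In this section, we prove Theorem \ref{thmA}. We start with the smooth input.

\begin{lemma}\label{smooth}
There are a homology sphere $Y$, contractible 2-handlebodies $C_g$ for $g\in G$, and a 2-handlebody $E$, all filling $Y$, such that
\[
C_g\cup-E\cong X_g\qquad\text{and}\qquad C_g\cup-C_e\cong S^4\qquad\text{for every }g\in G.
\]
\end{lemma}

\begin{proof}
Each $X_g$ is a cork twist of $X$. By the Separation Theorem of Melvin and Schwartz \cite[Theorem 0.1]{MS21}, we can use pairwise disjoint corks $(B_g,\tau_g)$ in $X$, for $g\ne e$, that are \emph{simple}. This implies that $B_g$ is a 2-handlebody, and that both its double and its double twisted by $\tau_g$ are $S^4$. Join the $B_g$ to a 4-ball along arcs, and call their boundary sum $C_e\subset X$. Isotope each $\tau_g$ to be the identity near the end of its arc. Let $C_g$ be the same manifold as $C_e$, with the boundary identification changed by $\tau_g$. Then both formulas hold with $-E=X-\inter C_e$.

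It remains to make $E$ a 2-handlebody. Build $X$ from $C_e$ with no 0-handles and one 4-handle. Let $x_1,\dots,x_k$ be the 1-handles. By Lemma \ref{slide}, we may assume that there are 2-handles whose attaching circles $\rho_1,\dots,\rho_k$ represent the corresponding free generators of $\pi_1(C_e\cup x_1\cup\dots\cup x_k)$. Transfer these $2k$ handles from $-E$ to every $C_g$. What is left of $E$ is a 2-handlebody. The class of $\rho_l$ in the free group depends only on how $\rho_l$ runs over the 1-handles, so every $C_g$ remains contractible. The first formula is unaffected. By Lemma \ref{cancel}(a), the new $C_g\cup-C_e$ is obtained from $S^4\#k(S^1\times S^3)$ by surgery on the $\rho_l$. These circles are homotopic to the cores, so the result is $S^4$ as in Lemma \ref{cancel}(b).
\end{proof}

\subsection{A common contact boundary}\label{common}

We claim that there are contractible Stein fillings $C_g'$ of one contact manifold $(Y',\xi')$, and fillings $E'$ and $D'$ of $Y'$, such that
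\begin{equation}\label{caps}
C_g'\cup-E'\cong X_g\qquad\text{and}\qquad C_g'\cup-D'\cong S^4\qquad\text{for every }g\in G.
\end{equation}
Every 2-handlebody has an almost complex structure, and each $C_g$ induces the plane field with $\theta=-2$. So Theorem \ref{simultaneous} applies to the $C_g$. By parts (1) and (2), the claim holds with $-E'=U\cup-E$ and $-D'=U\cup-C_e$.

We next show that $E'$ and $D'$ can be chosen to be Stein fillings of $(Y',\xi')$ when $b_2^-(X)$ is even. Put $p=b_2^+(E)=b_2^-(X)$ and $q=b_2^-(E)$. Every characteristic class $c\in H^2(E)$ is the first Chern class of an almost complex structure on $E$, and this structure gives
\[
\theta=c^2-2(1+p+q)-3(p-q).
\]
Hence $\theta=-2$ exactly when
\begin{equation}\label{parity}
c^2=\sigma(E)+4p.
\end{equation}
Suppose that $p$ is even. By Donaldson's theorem \cite{Don87} and the classification of indefinite forms, the intersection form of $E$ is either diagonalizable or even and indefinite. In the first case, give $c$ the coefficient $3$ on $p/2$ of the positive basis vectors and the coefficient $1$ on all the others. In the second case, $\sigma(E)+4p=8k$ for some integer $k$, and we take $c=2a+2kb$ for a hyperbolic pair $a,b$. In both cases \eqref{parity} holds. Now apply Theorem \ref{simultaneous} to the list consisting of the $C_g$, the manifold $E$, and a second copy $D$ of $C_e$. Part (3) gives \eqref{caps}, with $E'$ and $D'$ Stein fillings of $(Y',\xi')$.

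Conversely, suppose that $X=C\cup-E$, where $C$ is contractible and $C$ and $E$ are Stein fillings of the same contact manifold. Then $c=c_1(E)$ satisfies \eqref{parity}. Since $c^2\equiv\sigma(E)\pmod 8$, the number $p=b_2^-(X)$ is even.

\subsection{The group action}

We finish with the pinwheel construction of \cite{Mat96,MS21}, carried out with Weinstein handles. The group $G$ acts on $B^4\subset\mathbb C^2$ and preserves the standard contact form on $S^3$. Choose a Darboux ball $B\subset S^3$ whose translates are pairwise disjoint. Join $B$ to a copy of $(Y',\xi')$ by a Weinstein 1-handle, and use the action to attach a further copy at each $gB$. The result is a contact manifold
\[
Z=S^3\#\big(\#_{g\in G}\,Y'\big),
\]
on which $G$ acts by contactomorphisms.

For a function $a\colon G\to G$, fill $S^3$ by $B^4$ and fill the copy of $Y'$ at $gB$ by $C'_{a(g)}$. This gives a contractible Stein filling $C(a)$ of $Z$. Define another filling $\widehat E$ of $Z$ in the same way, using $E'$ at $B$ and $D'$ at every other translate. It is a Stein filling of $Z$ when $b_2^-(X)$ is even. By \eqref{caps},
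\[
C(a)\cup-\widehat E\cong X_{a(e)}\#S^4\#\cdots\#S^4\cong X_{a(e)}.
\]
An element $g\in G$ extends to a diffeomorphism from $C(a)$ to $C(a')$, where $a'(x)=a(g^{-1}x)$. Take $a(x)=x^{-1}$ and $C=C(a)$. Then $C\cup-\widehat E\cong X$, and twisting by $g$ gives $X_{a(g^{-1})}=X_g$. This proves Theorem \ref{thmA}. \hfill\qedsymbol

\begin{cor}\label{monodromy}
Let $X_0$ and $X_1$ be orientation-preservingly homeomorphic, closed, simply connected smooth 4-manifolds. Then some mapping class of a compact surface with boundary has two factorizations into the same number of right-handed Dehn twists, with the following property. The two Lefschetz fibrations over the disk have contractible total spaces, the first embeds in $X_0$, and replacing it by the second along their common open book gives $X_1$.
\end{cor}

\begin{proof}
Take the fillings $C_0'$ and $C_1'$ of Subsection \ref{common}. Each has a positive allowable Lefschetz fibration whose boundary open book supports $\xi'$ \cite{LP01,AO01,Pla04}. By the Giroux correspondence \cite{Gir02,BHH23}, the two open books become isotopic after positive stabilizations. These extend to stabilizations of the fibrations, which do not change the fillings. Both total spaces have Euler characteristic one, so each factorization has length equal to the first Betti number of the page.
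\end{proof}

\section{Contact corks of infinite order}\label{section-infinite}

In this section, we construct Stein structures on thickened 3-manifolds and deduce Theorem \ref{thmB}.

\subsection{Thickened sutured manifolds are Stein}

A sutured manifold $(M,\Gamma)$ is here a compact 3-manifold whose boundary is divided by a collection of circles $\Gamma$ into regions $R_+$ and $R_-$. We orient $\Gamma$ as $\partial R_+$, and use the notions of tautness and decomposition from \cite{Gab83}.

We describe a singular foliation of a surface by a 1-form $\beta$, defined up to multiplication by positive functions. The foliation is \emph{divided} by $\Gamma$ if $\beta$ is positive along $\Gamma$ and can be rescaled so that $\pm d\beta>0$ on $\inter R_\pm$. We need three results of Giroux \cite{Gir91}. A closed surface is convex with dividing set $\Gamma$ exactly when its characteristic foliation is divided by $\Gamma$. In that case, the surface can be isotoped to realize any other foliation divided by $\Gamma$. Finally, the characteristic foliation determines the contact structure near the surface.

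Let $F\subset M$ be a connected, properly embedded surface with nonempty boundary. Cutting along $F$ gives a manifold $M'$. Its boundary consists of $\partial M$ cut along $\partial F$, together with two copies $F_\pm$ of $F$, where $F_+$ is the copy whose orientation agrees with that of $\partial M'$. Let $\lambda$ be the Liouville form of a Weinstein structure on $F$, and let $\beta$ be a 1-form on $\partial M$ that is positive along $\partial F$. Choose a positively oriented coordinate $s$ on $\partial F$ and extend it to be constant along leaves. Near $\partial F$, both $\beta$ and $\lambda$ are positive multiples of $ds$. So they fit together to give a foliation $\beta'$ of $\partial M'$, equal to $\lambda$ on both $F_+$ and $F_-$.

\begin{lemma}\label{glue}
Suppose that $M'\times I$ has a Stein structure for which $\partial M'\times\{0\}$ has characteristic foliation $\beta'$. Then $M\times I$ has a Stein structure for which $\partial M\times\{0\}$ has characteristic foliation $\beta$.
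\end{lemma}

\begin{proof}
Choose the contact form to restrict to $\lambda$ on $F_\pm$. A neighborhood of each of these surfaces is then $F\times[-\varepsilon,\varepsilon]$ with the form $\lambda+dz$, and it meets $\partial M'\times\{0\}$ in $\{z=0\}$. Attach
\[
\big(F\times[-1,1]_q\times[-\varepsilon,\varepsilon]_p,\ \ \lambda+2p\,dq+q\,dp\big)
\]
along its faces $q=\pm1$, setting $z=\pm p$. This is the handle of \cite[Theorem 1.8]{Avd21}, and after rounding corners the result is again Weinstein.

With respect to the orientation of $\partial M'$, the form $d\lambda$ is positive on $F_+$ and negative on $F_-$. So $\partial_z$ points to opposite sides of $\partial M'\times\{0\}$ along $F_+$ and $F_-$. The half $p>0$ of the handle is therefore attached on the same side at both ends, and the result is $M\times I$. The surface $\partial M\times\{0\}$ is the union of $\partial M'-(F_+\cup F_-)$ with the annuli $\partial F\times[-1,1]\times\{0\}$.

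The hypersurface $\{p=0\}$, continued by $\{z=0\}$ into the collar of $M'\times I$, is invariant under the Liouville flow. Near the annuli, the Liouville form restricts to it as a positive multiple of $ds$. So after the corners are rounded, the leaves cross the annuli along the lines where $s$ is constant. The characteristic foliation is thus $\beta$ with a product annulus inserted along each component of $\partial F$, and this is isotopic to $\beta$.
\end{proof}

\begin{prop}\label{taut}
Let $(M,\Gamma)$ be a connected taut sutured manifold with nonempty boundary, and suppose that every component of $\partial M$ meets $\Gamma$. Then $M\times I$ has a Stein structure for which $\partial M\times\{0\}$ is convex with dividing set $\Gamma$.
\end{prop}

\begin{proof}
By \cite[Theorem 4.2]{Gab83}, there is a sequence of decompositions that ends in a product sutured manifold and has the following properties. Each decomposing surface $F$ is connected and has nonempty boundary. It meets each component of $R_\pm$ in a possibly empty family of parallel, coherently oriented, nonseparating arcs or circles. Gabai's sutures are annuli, and $\partial F$ may also contain coherently oriented copies of their cores. We regard these as small push-offs of components of $\Gamma$.

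We induct on the length of the sequence, allowing $M$ to be disconnected. If $M=R\times[0,1]$ is a product, then $M\times I=R\times D^2$ is Stein. The surface $\partial M\times\{0\}$ is the union of two pages of the boundary open book, so it is convex and divided by the binding.

Otherwise, let $F$ be the first surface and $(M',\Gamma')$ the result of decomposing along it. The region $R'_\pm$ is the union of $F_\pm$ with $R_\pm$ cut along $\partial F$.

We first find a form $\beta$ on $\partial M$ that is divided by $\Gamma$ and positive along $\partial F$. Since no component of $R_\pm$ is closed, there is a form $\beta$ that is positive along $\Gamma$ and has $\pm d\beta>0$ on $\inter R_\pm$. It is already positive along the push-offs. In each component of $R_\pm$ that meets the rest of $\partial F$, choose an interior closed curve crossing each of the parallel arcs or circles once. Add to $\beta$ a large multiple of a closed form supported near this curve and Poincar\'e dual to it, with the sign chosen so that $\beta$ has positive integral over each of those arcs or circles. Then add the differential of a function vanishing on $\Gamma$ to make $\beta$ pointwise positive along $\partial F$. Neither change affects $d\beta$ or the restriction of $\beta$ to $\Gamma$.

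We claim that the corresponding foliation $\beta'$ is divided by $\Gamma'$. The curve $\Gamma'$ consists of pieces of $\Gamma$, the part of $\partial F_+$ bordering $R_-$, and the part of $\partial F_-$ bordering $R_+$. When oriented as the boundary of $R'_+$, the last two kinds of pieces have the orientation of $\partial F$. So $\beta'$ is positive along $\Gamma'$, also after its corners are rounded.

Away from $\partial F_\pm$, the forms $d\beta$ and $d\lambda$ have the required signs. On a collar of $\partial F_+$, use coordinates $(s,t)$ with $t$ increasing along the leaves as they leave $F_+$. A positive multiple of $\beta'$ is $w(s,t)\,ds$, and its exterior derivative has the sign of $\partial w/\partial t$. Each leaf enters the collar in $R'_+$ and crosses $\Gamma'$ at most once there. After multiplying $\lambda$ by a small constant, we can choose $w$ to interpolate between the two given forms, increasing along the leaves in $R'_+$ and decreasing in $R'_-$. The same argument applies at $F_-$ with the leaves traversed backwards. This proves the claim.

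By the claim and Stokes' theorem, no component of $R'_\pm$ is closed, so the inductive hypothesis applies to $(M',\Gamma')$. By Giroux's flexibility theorem, we may assume that $\partial M'\times\{0\}$ has characteristic foliation $\beta'$. Lemma \ref{glue} now gives a Stein structure on $M\times I$ for which $\partial M\times\{0\}$ has characteristic foliation $\beta$. This foliation is divided by $\Gamma$.
\end{proof}

\subsection{Torus twists are contactomorphisms}

Let $P$ be the exterior of a knot $\kappa$, and let $F$ be a Seifert surface of minimal genus. Take coordinates $s,\vartheta\in\mathbb R/\Z$ on $\partial P$ in the directions of the longitude and the meridian. The form $\beta=ds$ is positive along $\partial F$. Cutting $P$ along $F$ gives a taut sutured manifold, whose suture is the core of the annulus between $F_+$ and $F_-$. The foliation $\beta'$ is divided by this suture, by the same interpolation as above.

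By Proposition \ref{taut}, Giroux's flexibility theorem and Lemma \ref{glue}, the manifold $P\times I$ has a Stein structure for which the characteristic foliation of $\partial P\times\{0\}$ consists of meridians. A neighborhood of this torus is therefore
\[
\big(T^2\times(-\varepsilon,\varepsilon),\ \ \alpha=ds+p\,d\vartheta\big).
\]
Choose a compact interval $L\subset(-\varepsilon,\varepsilon)-\{0\}$ on the side facing $P\times\{-1\}$, and put $N=T^2\times L$. For $v=(a,b)\in\Z^2$, choose a smooth function $\varphi$ supported in $L$ and depending linearly on $v$, with $\int p\,\varphi(p)\,dp=-a$ and $\int\varphi(p)\,dp=b$. Set
\[
f_v(s,\vartheta,p)=\Big(s-\int_{-\varepsilon}^p u\,\varphi(u)\,du,\ \ \vartheta+\int_{-\varepsilon}^p\varphi(u)\,du,\ \ p\Big).
\]
This map is the identity outside $N$, represents the torus twist along $v$, and satisfies $f_v^*\alpha=\alpha$. Moreover, $v\mapsto f_v$ is a homomorphism.

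\begin{proof}[Proof of Theorem \ref{thmB}]
A meridian in the torus $p=0$ is Legendrian. Its contact framing is the framing given by the torus, which is the 0-framing. Stabilize it $-m-1$ times away from $N$, and attach a Weinstein 2-handle along it. This gives a Stein structure on $C(\kappa,m)$, and the maps $f_v$ remain contactomorphisms of the boundary. This proves (1).

For (2), let $P\subset\partial C$ be the knot exterior bounded by $T$. Take a collar $P\times I\subset C$ with $P\times\{-1\}=P$, and give it the Stein structure above. After an isotopy, we may assume that $N$ is a collar of $T$ in $P\times\{-1\}$.

Build $C$ from $P\times I$ by attaching handles over $P\times\{1\}$, with no 0-handles and with $k$ handles of index one. By Lemma \ref{slide}, we may assume that $k+1$ of the 2-handles represent the meridian of the knot and the $k$ new free generators. Let $H$ consist of these 2-handles and the 1-handles, and put $C_1=(P\times I)\cup H$. The meridian normally generates $\pi_1(P)$, so $C_1$ is simply connected. It is a 2-handlebody with Euler characteristic one, so it is contractible. Since $N\subset\partial C\cap\partial C_1$, twisting $C$ by $f_v$ and twisting $C_1$ by $f_v$ are the same operation: both slit the ambient manifold along $N$ and reglue by $f_v$.

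Now form the contact connected sum of $\partial(P\times I)$ with $(S^3,\xi_0)$ at a point of $P\times\{1\}$. As in Lemma \ref{flexible}, the overtwisted disks allow us to attach $H$ by Weinstein handles, away from $N$. Attach a Weinstein 1-handle in the $S^3$ summand, and place the knot $r$ of Lemma \ref{key} in the resulting $S^1\times S^2$ summand, disjoint from the attaching spheres of $H$. As in Step 2 of Theorem \ref{simultaneous}, we obtain a Stein domain
\[
C'=\big((P\times I)\,\natural\,A\big)\cup H.
\]
Its boundary still contains $(N,\alpha)$, so the $f_v$ act on it by contactomorphisms.

Let $U$ consist of $h(r^*)$ and the 3-handle along the belt sphere of the extra 1-handle. These handles turn $A$ into $B^4$, so $C'\cup U\cong C_1$. Since $U$ is a homology cobordism and $r^*$ is nullhomotopic in $A$, the domain $C'$ is contractible. Finally, $U$ is a product over $N$. Hence twisting $C'$ by $f_v$ has the same effect as twisting $C_1$, and so the same effect as twisting $C$.
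\end{proof}

\begin{thebibliography}{CFHS96}

\bibitem[AK12]{AK12} S. Akbulut and \c{C}. Karakurt, \emph{Action of the cork twist on Floer homology}, Proceedings of the G\"okova Geometry-Topology Conference 2011, Int. Press, 2012.

\bibitem[AM97]{AM97} S. Akbulut and R. Matveyev, \emph{Exotic structures and adjunction inequality}, Turkish J. Math. 21 (1997).

\bibitem[AM98]{AM98} S. Akbulut and R. Matveyev, \emph{A convex decomposition theorem for 4-manifolds}, Internat. Math. Res. Notices (1998), no. 7.

\bibitem[AO01]{AO01} S. Akbulut and B. Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. 5 (2001).

\bibitem[AY13]{AY13} S. Akbulut and K. Yasui, \emph{Cork twisting exotic Stein 4-manifolds}, J. Differential Geom. 93 (2013).

\bibitem[Avd21]{Avd21} R. Avdek, \emph{Liouville hypersurfaces and connect sum cobordisms}, J. Symplectic Geom. 19 (2021); arXiv:1204.3145.

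\bibitem[Bay06]{Bay06} R. \.I. Baykur, \emph{K\"ahler decomposition of 4-manifolds}, Algebr. Geom. Topol. 6 (2006).

\bibitem[BHH23]{BHH23} J. Breen, K. Honda and Y. Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.

\bibitem[CE12]{CE12} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem[CH05]{CH05} V. Colin and K. Honda, \emph{Constructions contr\^ol\'ees de champs de Reeb et applications}, Geom. Topol. 9 (2005).

\bibitem[CEt20]{CEt20} J. Conway and J. B. Etnyre, \emph{Contact surgery and symplectic caps}, Bull. Lond. Math. Soc. 52 (2020); arXiv:1811.00387.

\bibitem[CFHS96]{CFHS96} C. L. Curtis, M. H. Freedman, W. C. Hsiang and R. Stong, \emph{A decomposition theorem for $h$-cobordant smooth simply-connected compact 4-manifolds}, Invent. Math. 123 (1996).

\bibitem[DG04]{DG04} F. Ding and H. Geiges, \emph{A Legendrian surgery presentation of contact 3-manifolds}, Math. Proc. Cambridge Philos. Soc. 136 (2004).

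\bibitem[DGS04]{DGS04} F. Ding, H. Geiges and A. I. Stipsicz, \emph{Surgery diagrams for contact 3-manifolds}, Turkish J. Math. 28 (2004).

\bibitem[Don87]{Don87} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. 26 (1987).

\bibitem[Eli89]{Eli89} Y. Eliashberg, \emph{Classification of overtwisted contact structures on 3-manifolds}, Invent. Math. 98 (1989).

\bibitem[Eli90]{Eli90} Y. Eliashberg, \emph{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. 1 (1990).

\bibitem[EH02]{EH02} J. B. Etnyre and K. Honda, \emph{On symplectic cobordisms}, Math. Ann. 323 (2002).

\bibitem[Gab83]{Gab83} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).

\bibitem[Gir91]{Gir91} E. Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991).

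\bibitem[Gir02]{Gir02} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM, Vol. II (Beijing, 2002).

\bibitem[Gom98]{Gom98} R. E. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).

\bibitem[Gom17]{Gom17} R. E. Gompf, \emph{Infinite order corks}, Geom. Topol. 21 (2017).

\bibitem[Hay21]{Hay21} K. Hayden, \emph{Corks, covers, and complex curves}, arXiv:2107.06856.

\bibitem[HKM00]{HKM00} K. Honda, W. H. Kazez and G. Mati\'c, \emph{Tight contact structures and taut foliations}, Geom. Topol. 4 (2000).

\bibitem[Laz20]{Laz20} O. Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. 13 (2020); arXiv:1810.11728.

\bibitem[LP01]{LP01} A. Loi and R. Piergallini, \emph{Compact Stein surfaces with boundary as branched covers of $B^4$}, Invent. Math. 143 (2001).

\bibitem[Mas24]{Mas24} T. Massoni, \emph{Taut foliations and contact pairs in dimension three}, preprint, 2024.

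\bibitem[Mat96]{Mat96} R. Matveyev, \emph{A decomposition of smooth simply-connected $h$-cobordant 4-manifolds}, J. Differential Geom. 44 (1996).

\bibitem[MS21]{MS21} P. Melvin and H. Schwartz, \emph{Higher order corks}, Invent. Math. 224 (2021); arXiv:1902.02840.

\bibitem[Pla04]{Pla04} O. Plamenevskaya, \emph{Contact structures with distinct Heegaard Floer invariants}, Math. Res. Lett. 11 (2004).

\bibitem[Ten26]{Ten26} Y. Teng, \emph{Infinite order corks that admit Stein structures}, arXiv:2608.17462.

\end{thebibliography}

\end{document}
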